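\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem*{add}{Addendum}
\newtheorem*{propA}{Proposition A}
\newtheorem*{propB}{Proposition B}
\newtheorem{Cla}{Claim}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\title{Harmonic Homeomorphisms which are not Diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

A homotopy equivalence between closed negatively curved manifolds has exactly one harmonic representative, by the theorems of Eells and Sampson \cite{ES}, Hartman \cite{Har} and Al'ber \cite{A}. For surfaces this representative is a diffeomorphism, as was shown by Schoen and Yau \cite{SY1} and by Sampson \cite{Sa}. Lawson and Yau conjectured the same in all dimensions, and Problem 111 of \cite{Y} asks whether it is at least one-to-one when its homotopy class contains a diffeomorphism.

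Farrell and Jones \cite{FJ} disproved the conjecture using exotic spheres. In each dimension $\geq 6$, Farrell, Jones and Ontaneda \cite{FJO} found harmonic homotopy equivalences which are not one-to-one, and Farrell, Ontaneda and Raghunathan \cite{FOR} answered Problem 111 negatively. Farrell and Ontaneda \cite{FO1} then produced, in each dimension $>10$, a harmonic map which is a limit of diffeomorphisms (hence cellular) without being a diffeomorphism. They extended these examples to branched covers in \cite{FO2}; see \cite{FO3} for a survey. In \cite{FO1} they conjectured that their result holds in all dimensions $\geq 6$. They also left open a question of Gabai: is a harmonic \emph{homeomorphism} between closed negatively curved manifolds necessarily a diffeomorphism? All of these constructions start from exotic smooth or PL structures. We know of no earlier examples in dimensions 3, 4 or 5, and of no earlier answer to Gabai's question in any dimension above two.

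In this paper we show that \emph{every closed manifold of dimension $\geq 3$ which admits negative curvature has two negatively curved metrics for which the harmonic map homotopic to the identity is a homeomorphism but not a diffeomorphism}. On a suitable finite cover of any closed real hyperbolic manifold of dimension $\geq3$, either one of the metrics can be the hyperbolic metric, and the other can have curvature as close to $-1$ as we please. These are Theorems \ref{T1} and \ref{T2}. They answer Gabai's question and prove the conjecture of \cite{FO1}, with the optimal bound 3 in place of 6. In both settings we also obtain harmonic maps homotopic to the identity which are not one-to-one (Theorem \ref{T3}). So the Lawson--Yau conjecture and Problem 111 have negative answers in dimensions 3, 4 and 5 as well.

The theorems come from two Propositions, each of which produces a harmonic map whose Jacobian changes sign. For Proposition A we write down a product of two shears and a linear map of $\R^{m-1}$ whose harmonic extension to hyperbolic $m$-space reverses orientation at a point, and we transplant it into a large embedded ball. For Proposition B there is no large ball to work in. Instead we put a slightly non-round cone point in the domain. Near this point a harmonic map is squeezed towards a hyperplane, and a small conformal change of the target is then enough to fold it. To pass from the Propositions to the theorems we follow a path of metrics until the harmonic map first ceases to be a diffeomorphism. This step is taken from \cite{FO1}. What we add to it is that, when the metrics are real analytic, the map is still a homeomorphism at that moment.

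Several other ideas have earlier sources. In Euclidean space of dimension $\geq3$, Wood \cite{W} gave a harmonic homeomorphism with critical points, and Laugesen \cite{La} gave homeomorphisms of the sphere whose Poisson extensions are not one-to-one. Our Lemma \ref{Lmodel} is a nonlinear relative of the latter; for the opposite behavior of surfaces see \cite{BH}. Obtaining pinched metrics by slow interpolation goes back to Gromov and Thurston \cite{GT} and to \cite{FJ}. The approximate harmonic maps of section 3 are modeled on those of Li and Tam \cite{LT}.

\section{Main results}

Manifolds are connected. For negatively curved metrics $\mu,\nu$ on a closed manifold $M$, let
\[ h(\mu,\nu):(M,\mu)\to(M,\nu) \]
be the harmonic map homotopic to $\id_M$. A metric is \emph{$\epsilon$-pinched} if its sectional curvatures lie in $(-1-\epsilon,-1+\epsilon)$; we always take $0<\epsilon<1$. It is \emph{$\epsilon$-close} to $g$ if it lies strictly between $(1+\epsilon)^{-1}g$ and $(1+\epsilon)g$. Spaces of metrics and of maps carry the $C^\infty$ topology.

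\begin{thm}\label{T1}
Given $m\geq3$ and $\epsilon$, there is an $R$ with the following property. Every closed real hyperbolic $m$-manifold $(M,g)$ containing an embedded ball of radius $R$ has $\epsilon$-pinched metrics $\mu$ and $\nu$ such that each of $h(\mu,g)$ and $h(g,\nu)$ is a homeomorphism but not a diffeomorphism.
\end{thm}

\begin{thm}\label{T2}
Let $(M,g)$ be any closed negatively curved manifold of dimension $m\geq3$. For every $\epsilon$ there are negatively curved metrics $\mu$ and $\nu$ on $M$, both $\epsilon$-close to $g$, such that $h(\mu,\nu)$ is a homeomorphism but not a diffeomorphism.
\end{thm}

\begin{add}
The metrics and maps in Theorems \ref{T1} and \ref{T2} can be taken real analytic. Each of the maps is the $C^\infty$ limit of a one-parameter family of diffeomorphisms, which are harmonic for metrics satisfying the same pinching or closeness conditions.
\end{add}

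\begin{rem}
By residual finiteness, every closed hyperbolic manifold has a finite cover containing an embedded ball of radius $R$. No cover is needed in Theorem \ref{T2}, but there we change both metrics. Both theorems are false for $m=2$, by \cite{SY1} and \cite{Sa}.
\end{rem}

\begin{thm}\label{T3}
Theorems \ref{T1} and \ref{T2} remain true if ``is a homeomorphism but not a diffeomorphism'' is replaced by ``has a disconnected point inverse'', and in the case of Theorem \ref{T1} one can then take $\mu=\nu$. In particular these harmonic maps are neither one-to-one nor cellular. Moreover the harmonic map heat flow starting at $\id_M$ fails to be one-to-one at all sufficiently large times.
\end{thm}

A smooth map $h:M\to M$ homotopic to the identity has a lift $\tilde h$ to the universal cover which commutes with the deck group. We say that $h$ \emph{folds} if the Jacobian of $\tilde h$ is negative somewhere. This is an open condition in the $C^1$ topology.

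\begin{propA}
Given $m\geq3$ and $\epsilon$, there is an $R$ such that every closed real hyperbolic $m$-manifold $(M,g)$ containing an embedded ball of radius $R$ has a metric $\mu$ satisfying:
\begin{enumerate}[{\rm(i)}]
\item $\mu$ is joined to $g$ by a path of $\epsilon$-pinched metrics.
\item Both $h(g,\mu)$ and $h(\mu,g)$ fold.
\end{enumerate}
\end{propA}

\begin{propB}
Let $(M,g)$ be a closed negatively curved manifold of dimension $m\geq3$. For every $\epsilon$ there are metrics $\mu$ and $\nu$ on $M$ satisfying:
\begin{enumerate}[{\rm(i)}]
\item Each is joined to $g$ by a path of negatively curved metrics $\epsilon$-close to $g$.
\item $h(\mu,\nu)$ folds.
\end{enumerate}
\end{propB}

We list the standard facts about harmonic maps that we use; a general reference is \cite{EL1}. The tension field is denoted by $\tau$.

\begin{enumerate}[(H1)]
\item The map $h(\mu,\nu)$ depends continuously on $(\mu,\nu)$; see \cite{Sa}, \cite{SY1}, \cite{EL2}. It is real analytic when $\mu$ and $\nu$ are \cite{Mo1}. The heat flow starting at the identity converges to it smoothly \cite{ES}, \cite{Har}.

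\item A harmonic map from a closed manifold to a nonpositively curved closed manifold minimizes energy in its homotopy class. Two such maps which are homotopic are joined by a geodesic homotopy with parallel variation field \cite{Har}, \cite{SY2}.

\item If $h$ is a harmonic map from a compact ball to a Hadamard manifold, then $|dh|$ at the center is at most a constant times the diameter of the image. The constant depends only on the dimension, the radius and a lower Ricci bound for the ball \cite{Ch}. By elliptic regularity, locally bounded sequences of such maps, for smoothly converging metrics, therefore have smoothly converging subsequences.

\item Let $h$ and $F$ be maps into a Hadamard manifold of curvature $\leq-1/4$, with $h$ harmonic, and let $D=\dist(h,F)$. Suppose that at each point $|dF(v)|\geq c|v|$ for all $v$ in some two-plane. Then, where $D>0$,
\[ \Delta D\geq-|\tau(F)|+\tfrac12c^2\tanh(D/2). \]
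\end{enumerate}

Fact (H4) is the computation of \cite{SY2}. Indeed, the Hessian of the distance function on a pair $(v,v')$ is the index form of the normal Jacobi field $J$ with end values $v^\perp,v'^\perp$. This is at least $\int_0^D\big((|J|')^2+|J|^2/4\big)\geq\frac12\tanh(D/2)|v^\perp|^2$. The given two-plane contains a unit vector whose image is perpendicular to the geodesic from $F$ to $h$, and (H4) follows by taking the trace.

\begin{proof}[Proof of the Theorems and the Addendum, assuming the Propositions]
Suppose $h$ folds, and let the Jacobian of $\tilde h$ be negative at $x$. Then $x$ is isolated in $\tilde h^{-1}(\tilde h(x))$ and has local degree $-1$. But $\tilde h$ is at bounded distance from the identity, so it is proper of degree $1$. Hence this point inverse contains a second point. By equivariance the second point is not in the orbit of $x$. Thus $h$ has a disconnected point inverse. Since folding is an open condition, Theorem \ref{T3} follows from the Propositions and (H1).

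Now give $M$ a real analytic structure; in the case of Theorem \ref{T1}, use the one defined by hyperbolic charts. Analytic metrics are dense among smooth ones: embed $M$ analytically in a Euclidean space \cite{Mo2}, extend the tensor, and approximate by polynomials.

Each Proposition gives a path of pairs of metrics from $(g,g)$ to a pair whose harmonic map folds. In Proposition A one entry, which may be either the first or the second, is constantly $g$; we leave that entry alone. The conditions on the metrics along the path are open, and so are the conditions that a map be a diffeomorphism and that it fold. We may therefore replace the path by a polygonal one with analytic vertices. By (H1) we obtain a continuous path $h_s$, $0\le s\le1$, of analytic harmonic maps such that $h_0$ is a diffeomorphism and $h_1$ is not.

There is a least $s_0>0$ for which $h_{s_0}$ is not a diffeomorphism. The map $h_{s_0}$ is analytic and is the limit of the diffeomorphisms $h_s$, $s<s_0$. By Lemma \ref{Lan} below it is a homeomorphism.
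\end{proof}

Section 2 contains four lemmas. Propositions A and B are proved in sections 3 and 4, which are independent of each other. From now on $n=m-1\geq2$.

\section{Preliminary Lemmas}

\begin{lem}\label{Lan}
Let $h$ be a real analytic map between closed real analytic manifolds. If $h$ is a uniform limit of homeomorphisms, then it is a homeomorphism.
\end{lem}

\begin{proof}
The map $h$ is onto. Let $X=h^{-1}(y)$. This is a compact analytic set, so it is a subcomplex of some triangulation \cite{Lo}, and hence a retract of a neighborhood $W$. Choose concentric small open balls $B\Subset B'$ about $y$ with $h^{-1}(B')\subset W$. For a homeomorphism $f$ close enough to $h$ we have
\[ X\subset f^{-1}(B)\subset h^{-1}(B')\subset W. \]
So the identity of $X$ factors through the cell $f^{-1}(B)$, and $X$ is contractible. On the other hand, by Borel and Haefliger \cite{BoH}, a compact real analytic set of dimension $d$ has a nonzero fundamental class in $H_d(X;\Z_2)$. Hence $d=0$ and $X$ is a point.
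\end{proof}

For the next lemma, let $\bH=\{(x,y):x\in\R^n,\ y>0\}$, with the metric $g_\bH=y^{-2}(|dx|^2+dy^2)$ and base point $o=(0,1)$. Write $\n$ and $\Delta_0$ for the Euclidean gradient and Laplacian in $(x,y)$. Matrices carry the Hilbert--Schmidt norm. The hyperbolic Laplacian is $\Delta=y^2\Delta_0-(n-1)y\p_y$, and we put
\[ \mathcal L=\Delta_0-\frac{n+1}{y}\,\p_y. \]
A self-map of $\bH$ written as $(u,\,ye^\theta/\sqrt n)$ has, in the standard orthonormal frame, the tension field
\begin{equation}\label{Etension}
\begin{aligned}
\tau_i&=\sqrt n\,ye^{-\theta}\,(\mathcal Lu_i-2\n\theta\cdot\n u_i),\qquad 1\le i\le n,\\
\tau_m&=\Delta\theta-n+ne^{-2\theta}|\n u|^2.
\end{aligned}
\end{equation}

Call a diffeomorphism of $\R^n$ \emph{admissible} if it has the form $A\psi_1$, where $A\in GL^+(n,\R)$ and $\psi_s$, $0\le s\le1$, is a smooth isotopy from the identity which commutes with the translations of some lattice. The inverse $A^{-1}(A\psi_1^{-1}A^{-1})$ is then also admissible.

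\begin{lem}\label{Lmodel}
There is an admissible diffeomorphism $\varphi$ of $\R^n$ such that every harmonic map $U:\bH\to\bH$ at bounded distance from $(x,y)\mapsto(\varphi(x),y)$ has negative Jacobian at $o$.
\end{lem}

\begin{proof}
Let $\xi$ be a random vector in $\R^n$ with density proportional to $(1+|\xi|^2)^{-n-1}$. For a Lipschitz function $f$ put $Pf(x,y)=\E f(x+y\xi)$. The kernel $y^{n+2}(|x|^2+y^2)^{-n-1}$ is annihilated by $\mathcal L$, so $\mathcal LPf=0$. The operator $P$ fixes linear functions, and
\[ |Pf-f|\leq Cy\sup|\n f|,\qquad|\n Pf|\leq C\sup|\n f|. \]
Since $n!\,(1+|\xi|^2)^{-n-1}=\int_0^\infty s^ne^{-s}e^{-s|\xi|^2}ds$, the vector $\xi$ is distributed as $\sqrt T$ times a standard Gaussian vector, where $T>0$ is an independent nonconstant random variable. Therefore
\[ v_0:=\E(\cos\xi_1\cos\xi_2)-\E\cos\xi_1\;\E\cos\xi_2=\E e^{-T}-(\E e^{-T/2})^2>0. \]
Put $\Lambda=2/v_0$. For small $t>0$ define
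\[ \varphi(x)=\big(x_1+t\sin x_2,\ \ t^2x_2-\Lambda t\sin(x_1+t\sin x_2),\ \ tx_3,\ \dots,\ tx_n\big). \]
This is a composite of two periodic shears followed by $\mathrm{diag}(1,t^2,t,\dots,t)$, so it is admissible. All constants below are independent of $t$.

Let $v=P\varphi$ and $V=(v,y/\sqrt n)$. As $P(\sin x_2)$ does not depend on $x_1$, we have $|\n v_1|^2=1+O(t^2)$. Also $|\n v_j|=O(t)$ for $j\geq2$. By (\ref{Etension}), $|\tau(V)|=O(t^2)$. The map $V$ satisfies the hypothesis of (H4) on the plane spanned by $\p_1$ and $\p_y$, with $c$ independent of $t$.

The function $D=\dist(U,V)$ is bounded. Apply (H4) at a maximum point of $D-a\log\cosh\dist(o,\cdot)$, and let $a\downarrow0$. Since $\log\cosh\dist(o,\cdot)$ has bounded Laplacian, we get $D=O(t^2)$.

Given a point of $\bH$, normalize the domain and the target by Euclidean similarities so that this point and its image under $V$ become $o$. By (H3), $U$ then has bounded derivative on the unit ball about $o$. Subtracting the equations for $U$ and $V$ gives
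\[ |\Delta(U-V)|\leq C\big(|U-V|+|\n(U-V)|+t^2\big) \]
there. Interior $W^{2,p}$ estimates show that $U-V$ is $O(t^2)$ in $C^1$ near $o$. Writing $U=(u,ye^\theta/\sqrt n)$ in the original coordinates, we conclude that
\begin{equation}\label{EC1}
y^{-1}|u-v|+|\n(u-v)|+|\theta|+y|\n\theta|=O(t^2)\quad\text{on }\bH.
\end{equation}

For $2\leq j\leq n$ we need one more power of $t$. The function $z=(u_j-v_j)/y$ is bounded, and $|\n u_j|=O(t)$. By (\ref{Etension}) and (\ref{EC1}),
\[ \Delta z-(n+1)z=y\,\mathcal L(u_j-v_j)=2y\,\n\theta\cdot\n u_j=O(t^3). \]
The maximum principle, used as above, gives $z=O(t^3)$. Interior estimates then give $|\n(u_j-v_j)|=O(t^3)$.

Divide rows $2,\dots,n$ of the Euclidean Jacobian matrices of $U$ and $V$ at $o$ by $t$. The resulting matrices are bounded and differ by $O(t^2)$. Hence
\[ \det dU(o)=\det dV(o)+O(t^{n+1})=n^{-1/2}\det\big(\E\,d\varphi(\xi)\big)+O(t^{n+1}). \]
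The matrix $\E\,d\varphi(\xi)$ is the direct sum of $tI_{n-2}$ and
\[ \begin{pmatrix}1&t\,\E\cos\xi_2\\ -\Lambda t\,\E\cos\xi_1+O(t^2)&\ t^2\big(1-\Lambda\E(\cos\xi_1\cos\xi_2)\big)+O(t^3)\end{pmatrix}. \]
Its determinant is $t^n(1-\Lambda v_0)+O(t^{n+1})=-t^n+O(t^{n+1})$. Any sufficiently small $t$ proves the lemma.
\end{proof}

The two remaining lemmas are needed only for Proposition B. The first uses Morrey's comparison argument, in the form suited to nonpositively curved targets; compare \cite{KS}.

\begin{lem}\label{LC0}
Let $g_0$ be a nonpositively curved metric on the closed manifold $M$, negatively curved at some point. Consider the maps $h(\mu,\nu)$, where $\mu$ and $\nu$ are negatively curved and $\eta$-close to $g_0$. For small $\eta$ these maps form an equicontinuous family, and they tend uniformly to $\id_M$ as $\eta\to0$.
\end{lem}

\begin{proof}
Let $h=h(\mu,\nu)$. Work in a coordinate ball of fixed small radius, centered at an arbitrary point, on which $g_0$ is nearly Euclidean. Lift $h$ there to the universal cover of $(M,\nu)$. Let $e(r)=\int_{B_r}|dh|^2$, computed with the Euclidean metric on the domain. By the Poincar\'e inequality on the sphere there is a point $y$ with
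\[ \int_{\p B_r}\dist(h,y)^2\leq C_mr^2e'(r). \]
For $|z|=r$ and $0\le s\le1$, send $sz$ to the point at the fraction $s^b$ of the geodesic from $y$ to $h(z)$. By convexity of the distance function, this extension of $h|_{\p B_r}$ has energy at most
\[ \frac{1+C_mb^2}{m-2+2b}\,re'(r). \]
Fix $b>0$ so small that this coefficient is less than $1/(m-2+b)$. Since $h$ minimizes the $\mu$-energy and $\mu$ is nearly Euclidean, $(m-2+b)e(r)\leq re'(r)$. The total energy of $h$ is at most that of the identity, so $e(r)\leq Cr^{m-2+b}$. Morrey's Dirichlet growth theorem now gives a uniform H\"older bound.

Let $h_\infty$ be a uniform limit of such maps with $\eta\to0$. It is a continuous $W^{1,2}$ map homotopic to the identity. By lower semicontinuity its energy, as a self-map of $(M,g_0)$, is at most that of the identity. By (H2) it is a continuous minimizer, hence smooth and harmonic, and it is joined to the identity by a geodesic homotopy with parallel variation field. A parallel vector field on $(M,g_0)$ vanishes, because the curvature is negative at some point. So $h_\infty=\id_M$.
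\end{proof}

Let $\gamma_0$ be the round metric on $\bS^n\subset\R^m$ and put $\gamma_\kappa=\gamma_0-\kappa\,dx_m^2$. For $\delta>0$ and small $\kappa>0$ let $\gamma=(1+\delta)^2\gamma_\kappa$. Let $\mathcal C$ be the cone $\R^m-\{0\}$ with the metric $dr^2+r^2\gamma$, where $r=|z|$. The group $O(n)$ and the reflection $\iota:x_m\mapsto-x_m$ act isometrically on $\mathcal C$.

In the Appendix we check the following, for small $\kappa>0$. The first nonzero eigenvalue of $\gamma$ has multiplicity exactly $n$. If we write $\gamma=d\psi^2+b(\psi)^2d\omega^2$, with $\omega\in\bS^{n-1}$, then an orthonormal basis of its eigenspace is
\[ y_i=F(\psi)\,\omega_i,\qquad1\le i\le n. \]
Here $F$ is $\iota$-invariant, is positive away from the poles, and has simple zeros at the poles. As $\delta,\kappa\to0$, the map $(y_1,\dots,y_n)$ tends to a positive multiple of $(x_1,\dots,x_n)$.

An eigenfunction with eigenvalue $\lambda(\lambda+n-1)$ extends to a harmonic function on $\mathcal C$, homogeneous of degree $\lambda$. Let $0<\lambda<\lambda'$ be the two smallest positive degrees which occur, and put $Y=r^\lambda(y_1,\dots,y_n)$.

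\begin{lem}\label{Lcone}
Let $\delta>0$ and let $\kappa>0$ be sufficiently small, depending on $\delta$.
\begin{enumerate}[{\rm(1)}]
\item A bounded harmonic function $H$ on $\{0<|z|<r\}\subset\mathcal C$ extends continuously to $0$. The numbers $c_i(H)=s^{-\lambda}\int_{\bS^n}H(s\,\cdot)\,y_i\,d\mathrm{vol}_\gamma$ do not depend on $s<r$, and
\[ |c(H)|\leq Cr^{-\lambda}\sup|H|,\qquad|H(z)-H(0)-c(H)Y(z)|\leq C(|z|/r)^{\lambda'}\sup|H|, \]
where $C$ depends only on $\mathcal C$.
\item Let $G$ be a smooth function on $\mathcal C$, bounded near $0$, with $\Delta G\geq0$. Suppose $\Delta G=0$ wherever $|Y|$ is sufficiently large, and $\Delta G>0$ wherever $|Y|$ is sufficiently small and nonzero. Then $dY_1\wedge\dots\wedge dY_n\wedge dG$ is not identically zero.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Expand $H$ in eigenfunctions of $\gamma$. Boundedness excludes the negative powers of $|z|$. After removing the terms of degrees $0$ and $\lambda$, the rest has $L^2(\gamma)$ norm at most $C(s/r)^{\lambda'}\sup|H|$ on the sphere of radius $s$. Interior estimates on annuli turn this into the pointwise bound for $|z|\le r/2$. For $|z|\geq r/2$ the bound is trivial.

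(2) Let $S=|Y|=r^\lambda F$. Away from the axis, $(S,\psi,\omega)$ are coordinates, with $S$ ranging over $(0,\infty)$ for each $\psi$. Since $S\omega_i$ is harmonic, $\Delta S=(n-1)S/(rb)^2$. Hence
\[ \beta:=\frac{S\Delta S}{|dS|^2}=\frac{n-1}{b^2\big(\lambda^2+(F'/F)^2\big)} \]
depends only on $\psi$. It tends to $n-1$ at the poles. On the equator it equals $\beta_0=(n-1)/((1+\delta)\lambda)^2$. In the limit $\kappa=0$ we have $(1+\delta)^2\lambda(\lambda+n-1)=n$, so $\lambda<1$ and
\[ (1+\delta)^2\lambda^2=\frac{n\lambda}{\lambda+n-1}<1. \]
Thus for small $\kappa$ we have $\beta_0>n-1\geq1$, and $\beta$ is not constant.

Suppose that the form in (2) vanishes identically. The form $dY_1\wedge\dots\wedge dY_n$ is $SO(n)$-invariant, so averaging $G$ over $SO(n)$ preserves this condition as well as the hypotheses. We may then assume that $G$ is independent of $\omega$. The vanishing says that $G$ is also independent of $\psi$. So $G=\Gamma(S)$, and
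\[ \Gamma''(S)+\beta(\psi)\,\Gamma'(S)/S=\Delta G/|dS|^2. \]
For large $S$ the right side is zero, and comparing two values of $\beta$ gives $\Gamma'=0$. On the equator the equation shows that $S^{\beta_0}\Gamma'$ is nondecreasing, and strictly increasing for small $S$. Hence $\Gamma'\leq-cS^{-\beta_0}$ for small $S$, with $c>0$. As $\beta_0>1$, the function $G$ is unbounded near the vertex, a contradiction.
\end{proof}

\section{Proof of Proposition A}

We first work in $\bH$ with an arbitrary admissible diffeomorphism $A\psi_1$. Choose a smooth path $A_s$ in $GL^+(n,\R)$ from $I$ to $A$, and put $\varphi_s=A_s\psi_s$. Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Define diffeomorphisms and metrics by
\[ \Phi_s(x,y)=\big(A_s\psi_{s\chi(y)}(x),\,y\big),\qquad g_s=\Phi_s^*g_\bH. \]
Every $g_s$ is hyperbolic, and $g_0=g_\bH$. Define also
\[ F_s^+:(\bH,g_\bH)\to(\bH,g_s),\qquad F_s^-:(\bH,g_s)\to(\bH,g_\bH) \]
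by $F_s^\pm(x,y)=(x,c_s^\pm(x,y)\,y)$, where
\[ \sqrt n\,c_s^\pm(x,y)=\chi(y)\,\big|(d\varphi_s(x))^{\pm1}\big|+(1-\chi(y))\,\big|A_s^{\pm1}\big|. \]
Note that $F_0^\pm=\id$.

The functions $c_s^\pm$ and the Euclidean Jacobian matrix of $\Phi_s$ are periodic in $x$, independent of $y$ for $y\leq1$, and independent of $(x,y)$ for $y\geq2$. This has the following consequence.
\begin{enumerate}
\item[$(*)$] In the charts $(x,y)\mapsto(x_0+y_0x,\,y_0y)$, the metrics $g_s$, their inverses, and the functions $\log c_s^\pm$ are bounded on compact sets together with all derivatives in $(s,x,y)$. The bounds are independent of $(x_0,y_0)\in\bH$.
\end{enumerate}
In particular the $g_s$ are uniformly bi-Lipschitz to $g_\bH$. The maps $F_s^\pm$ move points a bounded distance, and their differentials are uniformly bounded below on horizontal vectors.

\begin{Cla}\label{Ctension}
Let $B(x,y)=1/(1+y)$. There is a constant $K$ such that
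\[ |\tau(F_s^\pm)|\leq Ks\,\Delta B\qquad\text{for all }s\in[0,1]. \]
Here $\Delta B$ is the same function for all the metrics $g_s$.
\end{Cla}

\begin{proof}
Since $\Phi_s$ preserves $y$, for every $g_s$ we have
\[ \Delta B=\frac{2y^2}{(1+y)^3}+\frac{(n-1)y}{(1+y)^2}\geq\frac y{(1+y)^2}. \]
The maps $\Phi_s\circ F_s^+$ and $F_s^-\circ\Phi_s^{-1}$ are self-maps of $(\bH,g_\bH)$, and it is enough to bound their tension fields. For $y$ small or large they have the form
\[ (x,y)\mapsto\big(f(x),\ y\,|df(x)|/\sqrt n\big). \]
For large $y$ we have $f=A_s^{\pm1}$, and the tension vanishes by (\ref{Etension}). For small $y$ we have $f=\varphi_s^{\pm1}$. Its second and third derivatives are $O(s)$, so the tension is $O(sy)$ by (\ref{Etension}). On the remaining compact range of $y$, periodicity and $\tau(F_0^\pm)=0$ give the bound $O(s)$.
\end{proof}

Now let $\varrho$ be large and put $\eta=\chi(2\dist(o,\cdot)/\varrho)$. This function equals $1$ on the ball of radius $\varrho/2$ about $o$ and vanishes outside the ball of radius $\varrho$. Its gradient and Hessian are $O(1/\varrho)$. Define a metric and two maps by
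\[ \mu|_z=g_{\eta(z)}|_z,\qquad F^\pm(z)=F^\pm_{\eta(z)}(z). \]
We regard $F^+$ as a map from $g_\bH$ to $\mu$, and $F^-$ as a map from $\mu$ to $g_\bH$.

By $(*)$, within any fixed distance of a point $z$, the objects $\mu$ and $F^\pm$ differ by $O(1/\varrho)$ in $C^2$ from $g_s$ and $F_s^\pm$ with $s$ frozen at the value $\eta(z)$. This holds uniformly in $z$. Therefore $\mu$ has sectional curvatures $-1+O(1/\varrho)$. The same holds along the path from $g_\bH$ to $\mu$ obtained by replacing $\eta$ with $a\eta$, $0\le a\le1$. The function $B$ has bounded gradient and Hessian, so Claim \ref{Ctension} also gives
\begin{equation}\label{Ebarrier}
|\tau(F^\pm)|\leq\Delta(K\eta B)+O(1/\varrho),
\end{equation}
where $\Delta$ is the Laplacian of the domain of $F^\pm$.

Suppose $(M,g)$ contains an embedded ball of radius $R=4\varrho$. It then contains two disjoint open balls of radius $2\varrho$. Identify each with the ball of that radius about $o$. Let $\varphi$ be as in Lemma \ref{Lmodel}. Carry out the construction above with $\varphi$ in the first ball and with $\varphi^{-1}$ in the second. Extend $\mu$ by $g$, the maps $F^\pm$ by the identity, and $\eta B$ by zero. For large $\varrho$ the metric $\mu$ satisfies (i) and has curvature $\le-1/4$. The maps $F^\pm$ are homotopic to $\id_M$, and (\ref{Ebarrier}) holds on all of $M$.

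Put $h^+=h(g,\mu)$ and $h^-=h(\mu,g)$. Let $D$ be the distance between the equivariant lifts of $h^\pm$ and $F^\pm$; it descends to a function on $M$. At a maximum point of $D+K\eta B$, either $D=0$ or, by (H4) and (\ref{Ebarrier}),
\[ 0\geq\tfrac12c^2\tanh(D/2)-O(1/\varrho). \]
So for large $\varrho$ we have $D\leq1$ at that point, and $D\leq1+K$ everywhere. Thus the lifts $\tilde h^\pm$ are at a distance from the identity which is bounded independently of $M$ and $\varrho$.

Suppose (ii) fails for a sequence of such manifolds with $\varrho\to\infty$. In a lift of the first ball consider $\Phi_1\circ\tilde h^+$. In a lift of the second consider $\tilde h^-\circ\Phi_1^{-1}$, where $\Phi_1$ is now the map built from $\varphi^{-1}$. Where $\eta=1$, the map $\Phi_1$ is an isometry from $\mu$ to $g_\bH$. So both composites are harmonic for $g_\bH$ on balls about $o$ whose radii tend to infinity. Both stay a uniformly bounded distance from $(\varphi(x),y)$. Indeed, $\Phi_1$ in the first case and $\Phi_1^{-1}$ in the second agree with this map for $y\le1$, and differ from it by a bounded horizontal vector for $y\geq1$.

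By (H3), after passing to a subsequence both composites converge smoothly on compact sets to harmonic maps of the kind considered in Lemma \ref{Lmodel}. Hence both have negative Jacobian at $o$ for large $\varrho$. Since $\Phi_1$ preserves orientation, $h^+$ and $h^-$ both fold. This contradiction proves Proposition A. \qed

\section{Proof of Proposition B}

Fix $p\in M$. We change $g$ several times near $p$. Each change can be made arbitrarily small in $C^0$, and is reached along a path of equally small negatively curved changes. This will give (i).

\medskip
\noindent{\bf The background metric.}
We may assume that $g$ is hyperbolic near $p$. This is a case of the local flexibility in \cite{BaH}, and the argument is short. In normal coordinates let $g'=dr^2+\sinh^2r\,\gamma_0$, so that $g'-g=O(r^2)$. Take a logarithmic cutoff $\chi_0(r)$, equal to $1$ near $0$, with small support and with $|r\chi_0'|+|r^2\chi_0''|$ small. For $0\le s\le1$, the 2-jet of $g+s\chi_0(g'-g)$ at any point of the support is close to the 2-jet at $p$ of a convex combination of $g$ and $g'$. The curvature tensor of that combination at $p$ is the same combination of the two curvature tensors, so it has negative sectional curvature.

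Now let $g$ be hyperbolic on a ball of small radius $2L$ about $p$. Choose a smooth convex function $f_0(r)$, equal to $r$ near $0$ and to $\sinh r$ for $r\geq L$. It exists because the tangent line to $\sinh$ at $L$ meets the diagonal over a point of $(0,L)$. For $0\le\sigma\le1$ put $f_\sigma=(1-\sigma)f_0+\sigma\sinh$, and let $g_\sigma=dr^2+f_\sigma^2\gamma_0$ on the ball and $g_\sigma=g$ elsewhere.

Recall from \cite{BO} that the sectional curvatures of a warped metric $dr^2+k(r)^2\gamma$ are convex combinations of
\begin{equation}\label{EBO}
-k''/k\qquad\text{and}\qquad\big(K_\gamma-(k')^2\big)/k^2.
\end{equation}
So $g_\sigma$ is negatively curved for $\sigma>0$, while $g_0$ is nonpositively curved and flat near $p$. All these metrics are $C^0$-close to $g=g_1$ when $L$ is small.

Multiply all metrics by one large constant, keeping the same notation. We can then assume that $f_0(r)=r$ for $r\leq3$, and so $L\geq3$. We identify the ball with $B_{2L}\subset\R^m$ and $p$ with $0$. Let $\chi(r)$ be a cutoff function equal to $1$ for $r\le L+1$ and to $0$ for $r\geq L+2$. On $r\geq L$ the metric $g_\sigma$ is independent of $\sigma$ and negatively curved.

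We will now choose parameters in the order $\delta,\kappa,\alpha,\zeta,t,\rho,\sigma$.

\medskip
\noindent{\bf The domain metric.}
Fix a smooth convex function $\ell$ on $[0,\infty)$ which vanishes near $0$, has $\ell''>0$ on $[1,2]$, and has $\ell'=1$ on $[3,\infty)$. Fix a cutoff function $\chi_1$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For $0<\sigma\le1$ define
\[ \mu_\sigma=dr^2+k(r)^2\,\gamma_{\kappa\chi(r)\chi_1(r/\sigma)},\qquad k(r)=f_\sigma(r)+\delta\chi(r)\,\sigma\ell(r/\sigma), \]
and extend it by $g$.

\begin{Cla}\label{Cdomain}
If $\delta>0$ is small, and $\kappa\geq0$ is small depending on $\delta$, then $\mu_\sigma$ is negatively curved for all $\sigma\in(0,1]$.
\end{Cla}

\begin{proof}
On $r\geq L+1$ the change from $g$ is small in $C^2$, uniformly in $\sigma$. Near $p$ we have $\mu_\sigma=g_\sigma$. On $0<r\le\sigma$ the fiber is round, $k''>0$ and $k'>1$, so (\ref{EBO}) applies. On $2\sigma\le r\le L+1$ the fiber is $\gamma_\kappa$, with $k''>0$ and $k'\geq1+\delta\ell'(2)>1$. So (\ref{EBO}) applies there once $\kappa$ is small.

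On $\sigma\le r\le2\sigma$ put $s=r/\sigma$. Then
\[ \sigma^{-2}\mu_\sigma=ds^2+\big(\sigma^{-1}f_\sigma(\sigma s)+\delta\ell(s)\big)^2\gamma_{\kappa\chi_1(s)},\qquad1\le s\le2. \]
This family extends smoothly to $\sigma=0$. For $\kappa=0$ it is a compact family of negatively curved metrics, by (\ref{EBO}), because $\ell'$ and $\ell''$ are positive on $[1,2]$. So it stays negatively curved for small $\kappa$.
\end{proof}

Decreasing first $\kappa$ and then $\delta$ to zero joins $\mu_\sigma$ to $g_\sigma$ through negatively curved metrics. Their $C^0$ distance from $g_\sigma$ is $O(\delta+\kappa)$. As $\sigma\to0$, the metrics $\mu_\sigma$ converge smoothly on compact subsets of $M-\{p\}$, and on $B_3-\{0\}$ the limit is the metric of the cone $\mathcal C$. We take $\kappa>0$ small enough for Lemma \ref{Lcone}, and we choose $\alpha\in(0,1)$ with
\begin{equation}\label{Egap}
\lambda(1+\alpha)<\lambda'.
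\end{equation}

\medskip
\noindent{\bf The target metric.}
Let $\zeta\geq0$ be a smooth function on $[0,\infty)$ with $\zeta(0)>0$ which vanishes on $[1,\infty)$. Put $Z_0(x)=x_m\zeta(|x|^2)$. For $q\in\bar B_1$ let $d_q$ be the distance from $q$ in the Hadamard manifold $(\R^m,dr^2+f_\sigma^2\gamma_0)$. For $0<\rho\le1$ and $0\le\sigma\le1$ put $w=(d_q^2+\rho^2)^{1/2}$ and
\[ \nu_{\sigma,q}=e^{2\phi}g_\sigma,\qquad\phi=t\,\chi(r)\Big(w^\alpha+\rho^\alpha Z_0\Big(\frac{x-q}\rho\Big)\Big). \]

\begin{Cla}\label{Ctarget}
If $\zeta$ is small in $C^2$ and $t\geq0$ is small, both independently of $q$, $\rho$ and $\sigma$, then $\nu_{\sigma,q}$ is nonpositively curved. It is negatively curved when $\sigma>0$.
\end{Cla}

\begin{proof}
On $r\geq L+1$ the function $\phi$ is $O(t)$ in $C^2$. Elsewhere we use the formula for a conformal change. For each two-plane $P$ it gives
\[ e^{2\phi}K_{\nu}(P)\leq K_{g_\sigma}(P)-\tr_P\Hess\phi. \]
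Since $\Hess(d_q^2/2)\geq g_\sigma$, we have
\[ \tr_P\Hess w^\alpha\geq\alpha w^{\alpha-2}\big(2-(2-\alpha)d_q^2/w^2\big)\geq\alpha^2w^{\alpha-2}. \]
The term containing $Z_0$ has Hessian at most $C\|\zeta\|_{C^2}\rho^{\alpha-2}$, and is supported where $w\leq C\rho$. So $\tr_P\Hess\phi\geq0$ on $r\le L+1$ when $\zeta$ is small.
\end{proof}

Decreasing $t$ to zero joins $\nu_{\sigma,q}$ to $g_\sigma$, and $|\phi|=O(t)$ uniformly. Thus for $\sigma>0$ the pairs $(\mu_\sigma,\nu_{\sigma,q})$ satisfy (i). It remains to find one whose harmonic map folds.

\medskip
\noindent{\bf Centering the harmonic map.}
By Lemma \ref{LC0}, if $\delta,\kappa,t,\sigma$ are small then the maps $h(\mu_\sigma,\nu_{\sigma,q})$ are as uniformly close to the identity as we wish, for all $q$ and $\rho$. In particular they take $\bar B_1$ into $B_2$, and
\[ q\mapsto h(\mu_\sigma,\nu_{\sigma,q})(p) \]
maps $\bar B_1$ to itself. This map is continuous by (H1), so it has a fixed point $q_\sigma$ by Brouwer's theorem.

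Keep $\rho$ fixed and let $\sigma\to0$. By Lemma \ref{LC0} and (H3), along a subsequence $q_\sigma\to q$, and the maps $h(\mu_\sigma,\nu_{\sigma,q_\sigma})$ converge to a map $h_\rho$ with $h_\rho(p)=q$. The convergence is uniform on $M$ and smooth away from $p$. So it suffices to prove that, for some $\rho$, the Jacobian of $h_\rho$ takes both signs on $B_1-\{0\}$.

Let $u=h_\rho-q:\bar B_1\to\R^m$. This map is continuous, $u(0)=0$, and $|u|\leq3$. Away from $0$ it is a harmonic map from $\mathcal C$ to the metric $e^{2\phi}|dx|^2$, where in the translated coordinates
\[ \phi(x)=t\rho^\alpha Z(x/\rho),\qquad Z(x)=(1+|x|^2)^{\alpha/2}+x_m\zeta(|x|^2). \]
That is,
\begin{equation}\label{Eu}
\Delta u=|du|^2\,(\n\phi)(u)-2\langle d(\phi\circ u),du\rangle,
\end{equation}
with norms and $\Delta$ taken for the cone metric on the domain and the Euclidean metric on the target.

Let $r_j=2^{-j}$. Let $H_j$ be the bounded $\R^m$-valued harmonic function on $B_{r_j}-\{0\}\subset\mathcal C$ with the same boundary values as $u$. Lemma \ref{Lcone}(1) gives linear maps $c^j=c(H_j):\R^n\to\R^m$. The $i$-th column of $c^0$ is $\int_{\bS^n}h_\rho\,y_i\,d\mathrm{vol}_\gamma$, since $y_i$ has mean zero. So if $\delta$, $\kappa$ and $t$ are small enough, then for all $\rho$ the map $c^0$ is as close as we wish to a fixed positive multiple $c^*$ of the standard inclusion $\R^n\to\R^m$.

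Choose a closed ball $\mathcal N$ about $c^*$ consisting of injective linear maps whose images do not contain the $m$-th coordinate vector. Fix $\delta$ and $\kappa$ so that, for all small $t$, the map $c^0$ lies in the concentric ball of half the radius. Then fix $\alpha$ and $\zeta$. The constants below may depend on these choices, but not on $t$ or $\rho$.

\begin{Cla}\label{Cdecay}
If $t$ is small enough, then for every $\rho\in(0,1]$ there is a $c_\rho\in\mathcal N$ such that
\[ |u(z)-c_\rho Y(z)|\leq C\,(|z|^\lambda+\rho)^{1+\alpha}\qquad\text{on }B_1. \]
\end{Cla}

\begin{proof}
We now have $w=(|x|^2+\rho^2)^{1/2}$, and
\[ |\n\phi|\leq Ctw^{\alpha-1},\qquad\Hess w^{1+\alpha}\geq\alpha w^{\alpha-1}|dx|^2. \]
By (\ref{Eu}), $|\Delta u|\leq Ct\,w(u)^{\alpha-1}|du|^2$. So for small $t$ the function $W=w(u)^{1+\alpha}$ satisfies
\[ \Delta W\geq\alpha w(u)^{\alpha-1}|du|^2-2w(u)^\alpha|\Delta u|\geq\tfrac\alpha2w(u)^{\alpha-1}|du|^2. \]
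Hence $|\Delta u|\leq Ct\,\Delta W$. For each unit vector $v$, the function $v\cdot(u-H_j)+CtW$ is therefore subharmonic on $B_{r_j}-\{0\}$. It is bounded, so the maximum principle applies; the harmonic function $r^{2-m}$ serves as a barrier at the vertex. Put
\[ e_j=\sup_{B_{r_j}}|u-H_j|,\qquad a_j=r_j^{-\lambda}\Big(\rho+\sup_{B_{r_j}}|u|\Big). \]
We obtain
\begin{equation}\label{Eej}
e_j\leq Ct\,a_j^{1+\alpha}\,r_j^{\lambda(1+\alpha)}.
\end{equation}

On $B_{r_j}$ we have $|H_j-H_{j-1}|\leq e_{j-1}$, again by the maximum principle. Apply Lemma \ref{Lcone}(1) to $H_0$ and to each $H_j-H_{j-1}$, and add. Since $u(0)=0$ we have $|H_k(0)|\leq e_k$, and so
\begin{align}
|c^j-c^{j-1}|&\leq Cr_j^{-\lambda}e_{j-1},\label{Ecj}\\
\sup_{B_{r_k}}|u-c^kY|&\leq2e_k+Cr_k^{\lambda'}+C\sum_{j=1}^k(r_k/r_j)^{\lambda'}e_{j-1}.\label{Erem}
\end{align}

Let $J$ be the largest integer with $r_J^\lambda\geq\rho$. For $k\leq J$, the inequalities (\ref{Eej})--(\ref{Erem}) give
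\[ a_k\leq C_0+C_0\,t\sum_{j=0}^ka_j^{1+\alpha}r_j^{\lambda\alpha}, \]
where we may take $C_0\geq4\geq a_0$. Trivially $a_k\leq2^\lambda a_{k-1}$. Take $t$ so small that $t\,(2^{\lambda+1}C_0)^{1+\alpha}\sum_{j\geq0}r_j^{\lambda\alpha}\leq1$. Then induction gives $a_k\leq2C_0$ for all $k\leq J$.

Consequently $e_j\leq Ct\,r_j^{\lambda(1+\alpha)}$ for $j\le J$. Put $c_\rho=c^J$. By (\ref{Ecj}), $|c_\rho-c^k|\leq Ct\,r_k^{\lambda\alpha}$ for $k\le J$. In particular $c_\rho\in\mathcal N$ when $t$ is small. By (\ref{Egap}), the right side of (\ref{Erem}) is at most $Cr_k^{\lambda(1+\alpha)}$. So $|u-c_\rho Y|\leq Cr_k^{\lambda(1+\alpha)}$ on $B_{r_k}$ for every $k\le J$. Since $r_J^\lambda<2^\lambda\rho$, this proves the claim.
\end{proof}

\medskip
\noindent{\bf The fold.}
Fix $t>0$ as in Claim \ref{Cdecay}. Let $N_\rho$ be the unit normal to the image of $c_\rho$ with positive last coordinate. Let $\rho\to0$ along a sequence for which $c_\rho\to c\in\mathcal N$. Then $N_\rho\to N$, where $N$ is normal to the image of $c$ and has last coordinate $N_m>0$. Define
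\[ U_\rho(z)=\rho^{-1}u(\rho^{1/\lambda}z),\qquad G_\rho=\rho^{-\alpha}N_\rho\cdot U_\rho. \]
The domains of these maps exhaust $\mathcal C$. Claim \ref{Cdecay} gives
\begin{equation}\label{Egrowth}
|U_\rho-c_\rho Y|\leq C\rho^\alpha(1+|z|^\lambda)^{1+\alpha},\qquad|G_\rho|\leq C(1+|z|^\lambda)^{1+\alpha}.
\end{equation}

The map $U_\rho$ is harmonic for the target metric $e^{2t\rho^\alpha Z}|dx|^2$. This metric is a coordinate expression of $\rho^{-2}\nu_{0,q}$, which is nonpositively curved, and it tends smoothly to the Euclidean metric. By (H3), $U_\rho\to cY$ smoothly on compact subsets of $\mathcal C$. Equation (\ref{Eu}) gives
\[ \Delta G_\rho=t\,|dU_\rho|^2\,(N_\rho\cdot\n Z)(U_\rho)-2t\,\langle d(Z\circ U_\rho),d(N_\rho\cdot U_\rho)\rangle. \]
The right side converges smoothly. Its last term tends to zero because $N\cdot cY=0$. On the hyperplane $N^\perp$ we have $N\cdot\n Z=N_m\zeta(|x|^2)$. So by (\ref{Egrowth}) and interior estimates, a subsequence of the $G_\rho$ converges smoothly to a function $G$ on $\mathcal C$ with
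\[ \Delta G=tN_m\,|d(cY)|^2\,\zeta(|cY|^2),\qquad|G|\leq C(1+|z|^\lambda)^{1+\alpha}. \]

The map $c$ is injective, and $dY\neq0$ wherever $Y\neq0$, by homogeneity. So $G$ satisfies the hypotheses of Lemma \ref{Lcone}(2), and the $m$-form
\[ \Omega=dY_1\wedge\dots\wedge dY_n\wedge dG \]
is not identically zero.

Since $Y\circ\iota=Y$, the function $G-G\circ\iota$ is harmonic. Apply Lemma \ref{Lcone}(1) to it on $B_r$ and let $r\to\infty$. By (\ref{Egap}) it is a constant plus a linear combination of the $Y_i$. Thus it is both even and odd under $\iota$, and so $G\circ\iota=G$. It follows that $\iota^*\Omega=\Omega$. But $\iota$ reverses orientation. Hence $\Omega$ is positive at some point of $\mathcal C$ and negative at its mirror image.

Finally, use linear coordinates on the target adapted to the splitting $\R^m=c_\rho(\R^n)\oplus\R N_\rho$. They show that $\rho^{-\alpha}U_\rho^*(dx_1\wedge\dots\wedge dx_m)$ converges to a nonzero constant multiple of $\Omega$. So for some small $\rho$ the Jacobian of $h_\rho$ takes both signs on $B_1-\{0\}$. For this $\rho$ and a suitable small $\sigma>0$, the map $h(\mu_\sigma,\nu_{\sigma,q_\sigma})$ folds. This proves Proposition B. \qed

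\section*{Appendix}

We verify the statements about the spectrum of $\gamma$ made before Lemma \ref{Lcone}. A constant factor does not affect them, so it is enough to consider $\gamma_\kappa=\gamma_0-\kappa\,dx_m^2$.

The first nonzero eigenvalue of $\gamma_0$ is $n$, with eigenfunctions $x_1,\dots,x_m$. For small $\kappa$ let $\Pi_\kappa$ be the spectral projection of $\gamma_\kappa$ for the eigenvalues near $n$. It has rank $m$, depends smoothly on $\kappa$, and commutes with $O(n)$ and $\iota$. By Schur's lemma, $\Pi_\kappa x_1,\dots,\Pi_\kappa x_n$ are eigenfunctions with a common eigenvalue $E_1(\kappa)$, and $\Pi_\kappa x_m$ is an eigenfunction with an eigenvalue $E_m(\kappa)$.

Write $\langle\,\cdot\,\rangle$ for the average over the round sphere. Then
\[ \langle x_i^2\rangle=\frac1m,\qquad\langle x_m^4\rangle=\frac3{m(m+2)},\qquad\langle x_1^2x_m^2\rangle=\frac1{m(m+2)}. \]
The spherical gradients satisfy $\n x_i\cdot\n x_j=\delta_{ij}-x_ix_j$. Differentiating the Rayleigh quotient at $\kappa=0$ gives, for $i=1$ and $i=m$,
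\[ \frac1mE_i'(0)=\Big\langle(\delta_{im}-x_ix_m)^2-\tfrac12(1-x_m^2)(1-mx_i^2)\Big\rangle. \]
Hence
\[ E_1'(0)=\frac2{m+2},\qquad E_m'(0)=\frac{m(m-1)}{m+2}. \]
Since $m\geq3$, we have $E_1(\kappa)<E_m(\kappa)$ for small $\kappa>0$. So the first nonzero eigenvalue has multiplicity exactly $n$.

The map $(\Pi_\kappa x_1,\dots,\Pi_\kappa x_n):\bS^n\to\R^n$ is $O(n)$-equivariant and $\iota$-invariant. It therefore vanishes at the poles and has the form $F(\psi)\omega$, with $F$ invariant under $\iota$. As $\kappa\to0$ it tends to $(x_1,\dots,x_n)$ in $C^1$. So $F$ is positive between the poles and has simple zeros at them. Multiplying by a positive constant makes the components orthonormal.

\begin{thebibliography}{99}

\bibitem{A} S.I. Al'ber, {\em Spaces of mappings into a manifold of negative curvature}, Dokl. Akad. Nauk SSSR {\bf 178} (1968), 13--16.

\bibitem{BaH} C. B\"ar and B. Hanke, {\em Local flexibility for open partial differential relations}, Comm. Pure Appl. Math. {\bf 75} (2022), 1377--1415.

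\bibitem{BH} Y. Benoist and D. Hulin, {\em Harmonic quasi-isometries of pinched Hadamard surfaces are injective}, arXiv:2012.08307.

\bibitem{BO} R.L. Bishop and B. O'Neill, {\em Manifolds of negative curvature}, Trans. Amer. Math. Soc. {\bf 145} (1969), 1--49.

\bibitem{BoH} A. Borel and A. Haefliger, {\em La classe d'homologie fondamentale d'un espace analytique}, Bull. Soc. Math. France {\bf 89} (1961), 461--513.

\bibitem{Ch} S.-Y. Cheng, {\em Liouville theorem for harmonic maps}, Proc. Sympos. Pure Math. {\bf 36} (1980), 147--151.

\bibitem{EL1} J. Eells and L. Lemaire, {\em A report on harmonic maps}, Bull. London Math. Soc. {\bf 10} (1978), 1--68; {\em Another report on harmonic maps}, ibid. {\bf 20} (1988), 385--524.

\bibitem{EL2} J. Eells and L. Lemaire, {\em Deformations of metrics and associated harmonic maps}, Patodi Memorial Volume, Geometry and Analysis, Tata Inst., 1981, 33--45.

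\bibitem{ES} J. Eells and J.H. Sampson, {\em Harmonic mappings of Riemannian manifolds}, Amer. J. Math. {\bf 86} (1964), 109--160.

\bibitem{FJ} F.T. Farrell and L.E. Jones, {\em Negatively curved manifolds with exotic smooth structures}, J. Amer. Math. Soc. {\bf 2} (1989), 899--908.

\bibitem{FJO} F.T. Farrell, L.E. Jones and P. Ontaneda, {\em Examples of non-homeomorphic harmonic maps between negatively curved manifolds}, Bull. London Math. Soc. {\bf 30} (1998), 295--296.

\bibitem{FO1} F.T. Farrell and P. Ontaneda, {\em Harmonic cellular maps which are not diffeomorphisms}, Invent. Math. {\bf 158} (2004), 497--513; arXiv:math/0311175.

\bibitem{FO2} F.T. Farrell and P. Ontaneda, {\em Branched covers of hyperbolic manifolds and harmonic maps}, arXiv:math/0403140.

\bibitem{FO3} F.T. Farrell and P. Ontaneda, {\em Exotic structures and the limitations of certain analytic methods in geometry}, Asian J. Math. {\bf 8} (2004), 639--652.

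\bibitem{FOR} F.T. Farrell, P. Ontaneda and M.S. Raghunathan, {\em Non-univalent harmonic maps homotopic to diffeomorphisms}, J. Differential Geom. {\bf 54} (2000), 227--253.

\bibitem{GT} M. Gromov and W. Thurston, {\em Pinching constants for hyperbolic manifolds}, Invent. Math. {\bf 89} (1987), 1--12.

\bibitem{Har} P. Hartman, {\em On homotopic harmonic maps}, Canad. J. Math. {\bf 19} (1967), 673--687.

\bibitem{KS} N. Korevaar and R. Schoen, {\em Sobolev spaces and harmonic maps for metric space targets}, Comm. Anal. Geom. {\bf 1} (1993), 561--659.

\bibitem{La} R.S. Laugesen, {\em Injectivity can fail for higher-dimensional harmonic extensions}, Complex Variables Theory Appl. {\bf 28} (1996), 357--369.

\bibitem{LT} P. Li and L.-F. Tam, {\em Uniqueness and regularity of proper harmonic maps}, Ann. of Math. {\bf 137} (1993), 167--201.

\bibitem{Lo} S. \L ojasiewicz, {\em Triangulation of semi-analytic sets}, Ann. Scuola Norm. Sup. Pisa {\bf 18} (1964), 449--474.

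\bibitem{Mo1} C.B. Morrey, {\em On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations, I}, Amer. J. Math. {\bf 80} (1958), 198--218.

\bibitem{Mo2} C.B. Morrey, {\em The analytic embedding of abstract real-analytic manifolds}, Ann. of Math. {\bf 68} (1958), 159--201.

\bibitem{Sa} J.H. Sampson, {\em Some properties and applications of harmonic mappings}, Ann. Sci. \'Ecole Norm. Sup. {\bf 11} (1978), 211--228.

\bibitem{SY1} R. Schoen and S.-T. Yau, {\em On univalent harmonic maps between surfaces}, Invent. Math. {\bf 44} (1978), 265--278.

\bibitem{SY2} R. Schoen and S.-T. Yau, {\em Compact group actions and the topology of manifolds with non-positive curvature}, Topology {\bf 18} (1979), 361--380.

\bibitem{W} J.C. Wood, {\em Lewy's theorem fails in higher dimensions}, Math. Scand. {\bf 69} (1991), 166.

\bibitem{Y} S.-T. Yau, {\em Problem section}, in Seminar on Differential Geometry, Ann. of Math. Studies {\bf 102}, Princeton Univ. Press, 1982, 669--706.

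\end{thebibliography}
\end{document}
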